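\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}

\newcommand{\geh}{\mathfrak{g}}
\newcommand{\La}{\Lambda}
\newcommand{\Lt}{\widetilde{\Lambda}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\Rc}{\check{R}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\Vh}{\widehat{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Al}{\mathcal{A}_{\mathrm{loc}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Su}{\mathcal{S}}
\newcommand{\GG}{\mathcal{G}}
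\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\wt}{\operatorname{wt}}

\title{The complete set of ground states of Kirillov--Reshetikhin spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The use of one-dimensional configuration sums in statistical mechanics rests on a
hypothesis: the massive spin chain attached to a perfect crystal of level $\ell$ has one
pure ground state for each dominant weight of level $\ell$, and no others. We prove this
for the Kirillov--Reshetikhin modules of all nonexceptional affine types other than
$A_{2n}^{(2)}$, at every level and for every $0<q<1$. The classification covers all
infinite-volume ground states, with no assumption of periodicity or of a gap. In
particular the antiferromagnetic XXZ chain has exactly two pure ground states for every
$\Delta>1$.
\end{abstract}

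\maketitle

\section{Introduction}
The one-dimensional configuration sum $X$ was introduced in order to compute local
probabilities in solvable lattice models~\cite{Bax,KMN1}. Its evaluation by the fermionic
formula $M$ was conjectured by Hatayama et al.~\cite{HKOTT}. Schilling and
Shimozono~\cite{SS} proved $X=M$ for the crystals $B^{1,s}$, and Okado, Schilling and
Scrimshaw~\cite{OSS} completed the nonexceptional types.

The link between $X$ and the lattice model is a hypothesis about the spin chain built on
a perfect Kirillov--Reshetikhin (KR) module of level $\ell$~\cite{KMN1,DFJMN,JM}. It
says that the pure ground states are labelled by the dominant weights $\La$ of level
$\ell$. In the state $\La$, half of the chain should be the highest weight module
$V(\La)$, graded by Baxter's corner transfer matrix. At $q=0$ this is the path
realization of highest weight crystals. For $q\ne0$ it has served as a definition of the
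space of states, over formal power series in $q$~\cite{IIJMNT}.

The rigorous results known to us concern the XXZ chain, which is the case of $A_1^{(1)}$
at level one. Matsui~\cite{Ma1} showed that it has exactly two pure ground states when
the anisotropy $\Delta$ is large. Aizenman, Duminil-Copin and Warzel~\cite{ADW}
constructed two ground states for every $\Delta>1$. That there are no others appears as
an expectation in~\cite{Ry}. Baxter's formulas for the classical isotropic six-vertex
model were recently proved in~\cite{6V}. The ferromagnetic chain, whose ground states
were classified by Koma and Nachtergaele~\cite{KN}, has infinitely many nonperiodic ones.

In this paper we determine all ground states, at every level and for all $0<q<1$, in the
nonexceptional types other than $A_{2n}^{(2)}$ (Theorem~\ref{th:main}). Hence every
thermodynamic limit of ground states, with any boundary conditions, is a mixture of the
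states described by $X$ and $M$ (Corollaries~\ref{cor:limit} and~\ref{cor:X}). We do not
determine the excitation spectrum.

The expected states $\om_\La$ are built, as proposed in~\cite{DFJMN}, from the vertex
operators of~\cite{FR,DJO}; see also~\cite{Et}. We prove the convergence that this
requires. The main problem is to exclude other ground states, on which the quantum
affine algebra is not known to act. This takes four steps.

First, the conserved charges of the chain obey a Harnack inequality. It passes to every
translation invariant ground state, where the integrality of a winding number forces a
gap. Second, the gap makes the formal infinite coproducts of the Chevalley generators
converge, and they generate highest weight modules of some level $k$. Third, we show
that $k=\ell$ by comparing the energy of extremal weight vectors at the two levels.
Finally, an arbitrary pure ground state is shown to be a domain wall between two of the
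$\om_\La$, and a nontrivial domain wall cannot be stationary.

Several ideas are borrowed. The corner transfer matrix is used as a lattice boost as
in~\cite{Th}. Positivity of the energy is deduced from an inclusion of von Neumann
algebras, in the spirit of~\cite{Bo}. The nonlocal currents of section~\ref{s:sym} are
those of~\cite{BF}, and the moment bound used there adapts~\cite{AS}.

Section~\ref{s:chain} defines the chain and states the theorem. Vertex operators are
treated in section~\ref{s:VO} and the states $\om_\La$ in section~\ref{s:states}.
Section~\ref{s:ineq} extracts inequalities for finite chains. The gap is proved in
section~\ref{s:gap}, the symmetry and its level are found in section~\ref{s:sym}, and
the classification is completed in section~\ref{s:class}.

\section{The spin chain}\label{s:chain}

\subsection{Affine algebras}
Let $\geh$ be a nonexceptional affine algebra, not of type $A_{2n}^{(2)}$. We use the
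notation $I$, $\alpha_i$, $h_i$, $\La_i$, $\delta$, $h^\vee$ and $c=\sum a_i^\vee h_i$
of~\cite{Kac}. One has $a_i^\vee=1$ for $i=0$ and for at least one other node. Normalize
the invariant form by $(\delta,\lambda)=\lambda(c)$, so that
$d_i=(\alpha_i,\alpha_i)/2\in\frac12\Z$. For $\beta=\sum n_i\alpha_i$ put
$d(\beta)=\sum n_id_i$ and $\deg\beta=n_0$. Then $d(\delta)=h^\vee$ and $\deg\delta=1$.
Weights of modules are taken modulo $\delta$, and $P_k^+$ is the set of dominant weights
of level $k$.

Fix $q=e^{-\eta}\in(0,1)$ and put $q_i=q^{d_i}$. Let $U=U_q'(\geh)$ be the Hopf
$*$-algebra over $\C$ with generators $e_i$, $f_i$, $t_i^{\pm1}=q_i^{\pm h_i}$, antipode
$S$, and
\[
\Delta(e_i)=e_i\otimes1+t_i^{-1}\otimes e_i,\qquad
\Delta(f_i)=f_i\otimes t_i+1\otimes f_i,\qquad e_i^*=q_i^{-1}t_i^{-1}f_i .
\]
The order of tensor factors is that of~\cite{SS}. Let $U_i$ be generated by $e_i$, $f_i$
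and all $t_j^{\pm1}$. For a module $M$ and $\theta\in\C$, let $M_\theta$ be $M$ with
$e_i$ and $f_i$ multiplied by $e^{\ii d_i\theta}$ and $e^{-\ii d_i\theta}$. The letters
$C$ and $\epsilon$ denote positive constants that may change from line to line.

\subsection{Highest weight modules}
Let $\La\in P_k^+$. For every $q\in(0,1)$ the Drinfeld pairing is nondegenerate, and
$V(\La)=U^-/\sum_iU^-f_i^{\La(h_i)+1}$ is irreducible with the Weyl--Kac
character~\cite{Ta}. Its contravariant form is nondegenerate for all $q$ and, on each
graded piece, positive for small $q$. Hence it is positive. Write
$V(\La)=\bigoplus_\beta U^-_{-\beta}u_\La$, let $\Vh(\La)$ be the corresponding direct
product, and let $\Vb(\La)$ be the Hilbert completion. Let $D$ act on the piece $\beta$
by $d(\beta)$. Comparison with a Verma module gives
\begin{equation}\label{eq:trace}
\log\Tr e^{-sD}\le C/s\qquad(0<s\le1).
\end{equation}
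Put $\rho_\La=q^{2D}/\Tr q^{2D}$. If $k>0$ and $\La-\beta$ is a weight with classical
part $\mu$, then~\cite[Proposition 11.4]{Kac} gives
\begin{equation}\label{eq:parabola}
d(\beta)\ge \frac{h^\vee}{2k}|\mu|^2-C(1+|\mu|),
\end{equation}
with equality up to $O(1+|\mu|)$ for extremal weights.

If $M$ is finite-dimensional and unitary, then $M\otimes\Vb(\La)$ is for each $i$ a
Hilbert sum of finite-dimensional $U_i$-modules. A bounded operator between such spaces
is an \textbf{intertwiner} if it commutes with each $U_i$ on $U_i$-finite vectors.
Schur's lemma holds for $\Vb(\La)$, because its only singular vectors are the multiples
of $u_\La$.

\subsection{KR modules}
Fix a node $r\ne0$ and an integer $\ell\ge1$. Put $c_r=\max(1,1/d_r)$ and $s=c_r\ell$.
Let $W=W^{r,s}$ be the KR module. It is an irreducible subquotient of a tensor product
of $s$ copies of the fundamental module $W(\varpi_r)$ of~\cite{Ka}, with $e_0$ multiplied
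by $q^{(s+1-2m)/c_r}$ in the $m$-th copy. We use the following facts.
\begin{enumerate}
\item Over $\mathbb{Q}(q^{1/2})$, $W$ has a polarization and a crystal pseudobase
$B=B^{r,s}$ \cite{KMN2,OS}.
\item $B$ is perfect of level $\ell$~\cite{KMN2,FOS}. In particular $B\otimes B$ is
connected, each $\ve(b)$ has level at least $\ell$, and $\ve$ and $\vp$ map the elements
for which equality holds bijectively onto $P_\ell^+$.
\item The character of the irreducible KR module does not depend on
$q\in(0,1)$~\cite{Her}.
\end{enumerate}
Rational functions of $q^{1/2}$ without poles in $(0,1)$ form a principal ideal domain
$\mathcal{O}$, over which $W$ and $V(\La)$ are defined. By (3) every specialization of
$W$ is irreducible, so the polarization stays nondegenerate and hence positive. Thus $W$
is unitary for all $q$. We may realize $W$ and $V(\La)$ on fixed inner product spaces,
with generators depending continuously on $q$. Statements over $\mathbb{Q}(q^{1/2})$ hold
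when $q$ is transcendental.

Let $W^\vee$ be the conjugate space of $W$, with $e_i\bar w=-\overline{f_iw}$,
$f_i\bar w=-\overline{e_iw}$ and $t_i\bar w=\overline{t_i^{-1}w}$. It is unitary and has
the perfect crystal $B^\vee$. In an orthonormal basis $e_i$ acts on it by
$-q_i(e_it_i)^{T}$. So $W^\vee$ is the dual module defined by $S^{-1}$, twisted by
$e_i\mapsto q_ie_i$.

\subsection{The Hamiltonian}
For generic $\theta$ the module $W_\theta\otimes W$ is irreducible. Let
$\Rc(\theta):W_\theta\otimes W\to W\otimes W_\theta$ be the intertwiner fixing the tensor
square of the vector of weight $s\varpi_r$. It is rational in $e^{\ii\theta/2}$. By
Schur's lemma it is unitary, hence regular, for real $\theta$. We shall see
in~\eqref{eq:exchange} that $\Rc(0)=1$. Put $\hh=-\ii\Rc'(0)$. This operator is
self-adjoint and preserves weights. Differentiating the intertwining relation gives
\begin{equation}\label{eq:h}
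[\hh,\Delta(e_i)]=d_i\,(t_i^{-1}\otimes e_i-e_i\otimes1).
\end{equation}

\begin{example}\label{ex:XXZ}
For $A_1^{(1)}$ and $\ell=1$, up to a positive factor and an additive constant,
$\hh=\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y+\Delta\,\sigma^z\otimes\sigma^z$ with
$\Delta=(q+q^{-1})/2$.
\end{example}

Let $\A$ be the $C^*$-algebra $\bigotimes_{j\in\Z}\operatorname{End}W$. Let $\Al$ be its
subalgebra of local operators, and $\A_{>j}$, $\A_{\le j}$ the subalgebras of the two half
chains. Write $\hh_j$ and $\Rc_j$ for the action on the sites $j,j+1$. For an interval
$J$ let $H_J$ be the sum of the $\hh_j$ supported in $J$. For $a\in\Al$ put
$\partial a=\sum_j[\hh_j,a]$.

\subsection{Ground states}
A state $\om$ of $\A$ is a \textbf{ground state} if $\om(a^*\partial a)\ge0$ for all
$a\in\Al$. It is \textbf{gapped} if for some $\gamma>0$
\begin{equation}\label{eq:gapped}
\om(a^*\partial a)\ge\gamma\bigl(\om(a^*a)-|\om(a)|^2\bigr)\qquad(a\in\Al).
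\end{equation}
The following hold for any nearest neighbor interaction.
\begin{itemize}
\item[(G1)] The derivation $\ii\partial$ generates an automorphism group $\tau_t$. The
ground states form a compact face of the state space. In the GNS representation
$(\HH,\Om)$ of a ground state, $Ha\Om=(\partial a)\Om$ defines an essentially self-adjoint
operator $H\ge0$. The group $e^{\ii tH}$ lies in $\A''$ and implements
$\tau_t$~\cite[\S5.3.3, \S6.2]{BR}. In particular gapped states are pure.
\item[(G2)] If $a$ is local and $f$ is a Schwartz function, then $\int f(t)\tau_t(a)\,dt$
is within $O(L^{-\infty})$ of an operator supported in $[-L,L]$. This is a consequence of
the Lieb--Robinson bound~\cite{NS}.
\item[(G3)] For a gapped state, $\HH=\LL_j\otimes\RR_j$, where $\A_{\le j}$ acts
irreducibly on $\LL_j$ and $\A_{>j}$ acts irreducibly on $\RR_j$~\cite{Ma2}.
\item[(G4)] For a gapped state, $|\om(xy)-\om(x)\om(y)|\le Ce^{-\epsilon n}\|x\|\|y\|$ for
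bounded operators $x$ on $\LL_0$ and $y$ on $\RR_n$~\cite{HK,NS}.
\end{itemize}
We shall often use that, in an irreducible representation, a bounded sequence of
operators whose supports move to infinity has only scalars as weak limit points.

\begin{theorem}\label{th:main}
For $W=W^{r,c_r\ell}$ and every $0<q<1$ there are pairwise inequivalent states $\om_\La$,
$\La\in P_\ell^+$, with the following properties.
\begin{enumerate}
\item The ground states are exactly the convex combinations of the $\om_\La$.
\item Each $\om_\La$ is periodic, pure and gapped.
\item $\A_{>0}$ acts irreducibly on $\Vb(\La)$, and for local $a\in\A_{>0}$
\[
\om_\La(a)=\frac{\Tr(q^{2D}a)}{\Tr(q^{2D})},\qquad [D,a]=\sum_{j\ge1}j\,[\hh_j,a].
\]
\end{enumerate}
\end{theorem}

The proof is completed in section~\ref{s:class}.

\section{Vertex operators}\label{s:VO}

\subsection{Admissible vectors}
For a finite-dimensional module $M$ and a dominant weight $\La'$ put
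\[
M[\La']=\{w\in M\mid e_i^{\La'(h_i)+1}w=0\text{ for all }i\in I\}.
\]
The $U$-linear maps $\Phi:V(\La)\to M\otimes\Vh(\La')$ are called \textbf{vertex
operators}. They correspond bijectively to the vectors $w\in M[\La']$ of weight
$\La-\La'$~\cite{DJO}. The correspondence goes through the singular vector
$v=\Phi u_\La=\sum_\beta v_\beta$, which is determined by
\begin{equation}\label{eq:sing}
v_0=w\otimes u_{\La'},\qquad(1\otimes x)v=(S(x)\otimes1)v\quad(x\in U^+).
\end{equation}

\begin{lemma}\label{lem:adm}\mbox{}
\begin{enumerate}
\item If $M[\La']\ne0$ for one $\La'\in P_k^+$, then the same holds for all
$\La'\in P_k^+$.
\item Let $\La'\in P_\ell^+$ and let $q$ be transcendental. Then $\dim M[\La']\le1$ for
every tensor product $M$ of copies of $W$ and $W^\vee$. For $M=W$ or $W^\vee$ it is a line
of weight $\vp(b)-\ve(b)$, where $\ve(b)=\La'$.
\end{enumerate}
\end{lemma}
\begin{proof}
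(1) Let $\La''\in P_k^+$. Some tensor product $N$ of fundamental modules has an extremal
vector of weight $\La'-\La''$. This vector lies in $N[\La'']$ and gives a vertex operator
$\Psi$. Let $M^z$ be $M$ with every $e_i$ multiplied by $z$ and every $f_i$ by $z^{-1}$.
For $v\ne0$ as in~\eqref{eq:sing}, the series
$\sum_\beta z^{\operatorname{ht}\beta}(1\otimes\Psi)v_\beta$ is singular. Its coefficient
of $u_{\La''}$ is a nonzero element of $(M^z\otimes N)[\La'']$ over $\C((z))$. The
$R$-matrix carries it to $(N\otimes M^z)[\La'']$. The latter space is defined over
$\C(z)$, so it contains a nonzero polynomial in $z$. The top coefficient of this
polynomial lies in $N\otimes M[\La'']$.

(2) Reduction at $q=0$ maps a lattice of $M[\La']$ into the span of the crystal elements
with $\ve(b)\le\La'$. By perfectness there is exactly one such element. It remains to show
that $W[\La']\ne0$, since $w\in W[\La']$ of weight $\La-\La'$ gives
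$\bar w\in W^\vee[\La]$. By (1) we may take $\La'=\ell\La_0$.

If $c_ra_r^\vee=1$, use the extremal vector of weight $\ell\varpi_r$. In the other cases we
use the classical decomposition of $W$~\cite{HKOTT,Her}, in the standard coordinates
$\epsilon_i$. In types $B_n^{(1)}$, $D_n^{(1)}$, $A_{2n-1}^{(2)}$ there is a classical
highest weight vector $w$ of weight $0$ or $\ell\epsilon_1$, and
$\alpha_0=-\epsilon_1-\epsilon_2$. In types $D_{n+1}^{(2)}$ and $C_n^{(1)}$ there is one of
weight $0$, and $\alpha_0=-\epsilon_1$ and $-2\epsilon_1$ respectively. The coordinates of
the weights of $W$ are at most $\ell$ in absolute value, or $2\ell$ in type $C_n^{(1)}$.
Hence $e_0^{\ell+1}w=0$.
\end{proof}

\subsection{Convergence}
In the rest of this section $M$ is $W$ or $W^\vee$. Let
$\Theta_\gamma=\sum y\otimes x\in U^-_{-\gamma}\otimes U^+_\gamma$ be the components of the
quasi-$R$-matrix~\cite[\S4.1]{Lu}, where Lusztig's parameter is $q^{-1}$.

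\begin{lemma}\label{lem:Theta}
On $M\otimes M^\vee$ one has
$\|\Theta_\gamma\|\le Cq^{-(h^\vee+2\ell-\epsilon)\deg\gamma}$, locally uniformly in $q$.
\end{lemma}
\begin{proof}
Consider $\Theta(z)=\sum_\gamma z^{\deg\gamma}\Theta_\gamma$ on a product of two
fundamental modules. Up to Cartan factors and inversion it is the normalized $R$-matrix
times a scalar series. The denominators of the normalized $R$-matrices have their zeros at
points $\zeta q^m$, with $\zeta$ a root of unity and
$0<m\le h^\vee$~\cite[Appendix]{KKOP2}. The scalar is a finite product of factors
$(\zeta q^mz;q^{2h^\vee})_\infty^{\pm1}$ with $m\ge0$; see~\cite[Appendix A]{AK}
and~\cite[\S2]{KKOP1}. None of these factors has a zero or a pole in $|z|<q^{h^\vee}$.

Both $M$ and $M^\vee$ are subquotients of tensor products of fundamental modules with
parameters $\zeta q^m$, $|m|\le\ell-1/c_r$. The universal $R$-matrix is multiplicative on
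tensor products. So on $M\otimes M^\vee$ we have $\Theta(z)=a(z)N(z)$, where $N$ is
polynomial in $z$ and $a$ is a product of such factors, holomorphic for
$|z|<q^{h^\vee+2\ell-2/c_r}$. The Taylor coefficients of $\Theta$ and $a^{-1}$ lie in
$\mathcal{O}$, so those of $N$ do as well. Apply Cauchy's estimate.
\end{proof}

\begin{prop}\label{pp:conv}
Let $\La'\in P_\ell^+$. In~\eqref{eq:sing} one has
$\|v_\beta\|\le Cq^{(1+\epsilon)d(\beta)}\|w\|$, locally uniformly in $q$. The vertex
operator is a multiple of an isometric intertwiner $\Vb(\La)\to M\otimes\Vb(\La')$.
\end{prop}
\begin{proof}
We use a form of the quantum Knizhnik--Zamolodchikov equation. The Casimir operator
$\sum_\gamma\sum S(y)x$ acts on the piece $\beta$ of $V(\La')$ by $q^{-\chi(\beta)}$, where
$\chi(\beta)=2(\La',\beta)+2d(\beta)-(\beta,\beta)$~\cite[\S6.1]{Lu}. Let
$G_\beta\in\operatorname{End}M$ be the partial trace of $|v_\beta\rangle\langle v_\beta|$.
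Since $S(y)^*\in U^+$ and $S(S(y)^*)^*=y$, equation~\eqref{eq:sing} gives
\[
q^{-\chi(\beta)}G_\beta=\sum_\gamma\sum S(x)\,G_{\beta-\gamma}\,y .
\]
The transpose of $S(x)$ on $M$ is $q^{d(\gamma)}$ times the action of $x$ on $M^\vee$. So
the term $\gamma$ has norm at most $Cq^{d(\gamma)}\|\Theta_\gamma\|\|G_{\beta-\gamma}\|$.
Only those $\beta$ and $\gamma$ within a bounded distance of $\Z\delta$ contribute. For
$g_n=\sum_{\deg\beta=n}\|G_\beta\|$, Lemma~\ref{lem:Theta} yields
\[
q^{-2(\ell+h^\vee)n}g_n\le C\sum_{m=0}^nq^{-(2\ell-\epsilon)(n-m)}g_m .
\]
Thus $b_n=q^{-(2h^\vee+\epsilon/2)n}g_n$ satisfies
$b_n\le Cq^{\epsilon n/2}\max_{m\le n}b_m$ and is bounded. This proves the estimate.

For $\xi\in V(\La)$ the vector $\Phi\xi$ involves only $U_i$-strings of bounded length, on
which $f_i$ is bounded. By induction every $\Phi\xi$ has finite norm. The form
$\langle\Phi\xi,\Phi\xi'\rangle$ is contravariant, so it is a multiple of the inner
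product.
\end{proof}

\subsection{Unitarity}
\begin{theorem}\label{th:VO}
Let $\La'=\ve(b)$ and $\La=\vp(b)$ have level $\ell$, with $b$ in the crystal of $M$.
\begin{enumerate}
\item $\dim M[\La']=1$, and the normalized vertex operator
$\Phi:\Vb(\La)\to M\otimes\Vb(\La')$ is unitary.
\item Write $\Phi=\sum_aw_a\otimes\phi_a$ in an orthonormal basis of $M$. Then the
$\psi_a=\rho_\La^{1/2}\phi_a^*\rho_{\La'}^{-1/2}$ are the components of a unitary vertex
operator $\Vb(\La')\to M^\vee\otimes\Vb(\La)$. In particular
$\sum_a\phi_a\rho_\La\phi_a^*=\rho_{\La'}$, and the components of $\phi_a^*u_{\La'}$ decay
exponentially in $D$.
\item $M[\La'']=0$ if $\La''$ has level less than $\ell$.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemma~\ref{lem:adm} provides a vector $w(q)\in M[\La']$ over $\mathcal{O}$ that vanishes
nowhere. Let $\Phi$ be the corresponding isometry.

Suppose first that $q$ is transcendental. Then $M\otimes M$ is irreducible, because its
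crystal is connected, and so $\Rc(0)=1$. For real $\theta$ the operator $e^{\ii\theta D}$
intertwines $\Vb(\La)_\theta$ with $\Vb(\La)$. Hence
$\Phi(\theta)=(1\otimes e^{\ii\theta D})\Phi e^{-\ii\theta D}$ is an intertwiner into
$M_\theta\otimes\Vb(\La')$. Let $\Phi'$ be the isometric vertex operator for $M$ with
source $\Vb(\La')$. Both
\[
\Phi\,\Phi(\theta)^*\qquad\text{and}\qquad
(1\otimes\Phi'(\theta)^*)(\Rc(\theta)\otimes1)(1\otimes\Phi')
\]
are intertwiners $M_\theta\otimes\Vb(\La')\to M\otimes\Vb(\La')$. By adjunction such
intertwiners embed in $(N\otimes M)[\La']$, where the dual $N$ of $M_\theta$ is a twist of
$M^\vee$. By Lemma~\ref{lem:adm} and semicontinuity, this space has dimension at most one
for $\theta$ outside a discrete set. So the two operators are proportional. Letting
$\theta\to0$ shows that $\Phi\Phi^*$ is a scalar, and $\Phi$ is onto.

Now let $q$ be arbitrary. Taking adjoints in the intertwining relation for $e_i^*$ gives
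\[
\phi_a^*e_i=t_{i,a}\,e_i\phi_a^*-\sum_{a'}(e_it_i)_{a'a}\,\phi_{a'}^*,
\]
where $t_iw_a=t_{i,a}w_a$. There is a similar relation with $e_i^*$ in place of $e_i$.
Conjugating by $q^D$ shows that $\sum_a\bar w_a\otimes q^D\phi_a^*q^{-D}$ is a vertex
operator for $M^\vee$. By Proposition~\ref{pp:conv} the components of $\phi_a^*u_{\La'}$
decay exponentially, locally uniformly in $q$. Hence $\sum_a\|\phi_a^*u_{\La'}\|^2$ is
continuous in $q$. It equals $\dim M$ for transcendental $q$, and therefore for all $q$.
So the image of $\Phi$ contains $M\otimes u_{\La'}$, which generates $M\otimes V(\La')$.
Thus $\Phi$ is unitary, and uniqueness follows from Proposition~\ref{pp:conv} and Schur's
lemma.

Applying (1) to $M^\vee$ gives (2) up to a positive constant. The constant is $1$, as one
sees by taking the trace of $\sum_a\phi_a\rho_\La\phi_a^*$.

If (3) fails, then $M[\La'']\ne0$ for all $\La''\in P_{\ell-1}^+$ by
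Lemma~\ref{lem:adm}(1). Choose $i\ne0$ with $a_i^\vee=1$. The lines $M[\La''+\La_0]$ and
$M[\La''+\La_i]$ both contain $M[\La'']$, so they coincide. Therefore
$M[\ell\La_0]=M[\ell\La_i]$. This line is killed by every $e_j$. Having level zero, it is
a trivial submodule of $M$, which is impossible.
\end{proof}

\section{The states $\om_\La$}\label{s:states}

\subsection{The half chain}
Fix $\La=\La^{(0)}\in P_\ell^+$. Define a periodic sequence $(\La^{(j)})_{j\in\Z}$ by
$\La^{(j-1)}=\vp(b_j)$ and $\La^{(j)}=\ve(b_j)$ with $b_j\in B$. Write $V_j$, $u_j$,
$D_j$, $\rho_j$ for the objects attached to $\Vb(\La^{(j)})$. By Theorem~\ref{th:VO} we
identify $V_{j-1}=W\otimes V_j$, where $W$ is the site $j$. Then $\A_{>j}$ acts on $V_j$.
The states $\Tr(\rho_j\,\cdot\,)$ are compatible and define a periodic state $\om_\La$ of
$\A$.

For real $\theta$ put $Y_j(\theta)=e^{\ii\theta D_j}e^{-\ii\theta D_{j+1}}$. Both
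$Y_{j-1}(\theta)$ and $Y_j(\theta)\Rc_j(\theta)$ are unitary intertwiners
$W_\theta\otimes W\otimes V_{j+1}\to V_{j-1}$. Hence
\begin{equation}\label{eq:exchange}
Y_{j-1}(\theta)=\lambda_j(\theta)\,Y_j(\theta)\,\Rc_j(\theta),\qquad|\lambda_j(\theta)|=1.
\end{equation}
In particular $\Rc(0)=1$.

\begin{lemma}\label{lem:local}
There is $\theta_0>0$ such that, for local $a\in\A_{>j}$, the function
$Y_j(\theta)aY_j(\theta)^*$ extends to a holomorphic function on $|\theta|<\theta_0$ with
values in $\A_{>j}$. It does not depend on $\La$, and its derivative at $0$ is
$\ii\sum_{m>j}[\hh_m,a]$. The group $\Ad e^{\ii\theta D_j}$ acts on $\A_{>j}$ by
automorphisms independent of $\La$, and $[D_j,a]=\sum_{m>j}(m-j)[\hh_m,a]$.
\end{lemma}
\begin{proof}
Put $a_m=\Ad(\Rc_m\cdots\Rc_{j+1})(a)$. For large $m$ it is supported on the sites
$\le m+1$. Let $a_m'$ be $a_m$ minus its normalized partial trace over the site $m+1$. Then
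$a_{m+1}-a_m=(\Ad\Rc_{m+1}-1)(a_m')$, so
\[
\|a'_{m+1}\|\le2\|a_{m+1}-a_m\|\le C|\theta|\,\|a_m'\|.
\]
Thus $a_m$ converges uniformly for small complex $\theta$, and $a_m'\to0$. For real
$\theta$, equation~\eqref{eq:exchange} gives $Y_jaY_j^*=Y_ma_mY_m^*$, and $Y_m$ commutes
with $a_m-a_m'$. Hence $Y_jaY_j^*=\lim a_m$. The last assertion follows from
$e^{\ii\theta D_j}=Y_j\cdots Y_{n-1}e^{\ii\theta D_n}$ with $n$ large, and the group law.
\end{proof}

\begin{prop}\label{pp:irred}
The representations of $\A_{>0}$ on the spaces $\Vb(\La)$ are irreducible and pairwise
inequivalent.
\end{prop}
\begin{proof}
The commutant $\mathcal{T}$ of $\A_{>0}$ consists of operators on $V_1$. By
Lemma~\ref{lem:local} it is invariant under $\Ad e^{\ii\theta D_0}$ and
$\Ad e^{\ii\theta D_1}$. Up to the same rescaling, both groups restrict to the modular
group of $\om_\La$ on $\mathcal{T}$, so they agree there.

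Let $p\in\mathcal{T}$ project onto the closure of $\A_{>0}u_0$. It commutes with the
weights and with $D_0$, hence with $D_1$. So $pV_0$ contains the leading term
$w\otimes u_1$ of $u_0$, and therefore contains $W\otimes u_1$.

Suppose that $\La(h_i)>0$. Then $f_iw\ne0$, for otherwise $w\in W[\La^{(1)}-\La_i]$,
contrary to Theorem~\ref{th:VO}(3). So $f_iu_0$ is not orthogonal to $W\otimes u_1$. It
spans a graded piece of $V(\La)$ and $pV_0$ is graded, so $f_iu_0\in pV_0$. For local $a$
the coproduct gives $f_iau_0=af_iu_0+a'u_0$ with $a'$ local. Taking graded components
shows that $pV_0\cap V(\La)$ is stable under every $f_i$. Hence $p=1$.

Thus $u_0$ is separating for $\mathcal{T}$. If $x\in\mathcal{T}$ is homogeneous for $D_0$,
then $xu_0$ or $x^*u_0$ lies in $\C u_0$, so $x$ is a scalar. This proves irreducibility.

An equivalence between two of the representations preserves $D$ and the weights up to
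additive constants. It therefore preserves $e^{-\La}\operatorname{ch}V(\La)$, which
determines $\La$.
\end{proof}

\subsection{Sectors}
Let $\Lt\in P_\ell^+$ be a second weight, and mark its objects by a tilde. Consider the
Hilbert--Schmidt operators $\widetilde V_j\to V_j$. By Theorem~\ref{th:VO} the map
$\xi\mapsto\sum_a\phi_a^*\,\xi\,\tilde\psi_a^*$ is a unitary from the space with index $j$
onto the space with index $j-1$. For bounded $x$ it sends $x\tilde\rho_j^{1/2}$ to
$(1\otimes x)\tilde\rho_{j-1}^{1/2}$. We identify all these spaces and call the result the
\textbf{sector} $\HH_{\La,\Lt}$.

The algebra $\A_{>j}$ acts on the $j$-th space by left multiplication. A matrix unit at the
site $j$ acts by right multiplication by $\tilde\psi_{a'}^*\tilde\psi_a$. So $\A_{\le j}$
acts through the half chain of $W^\vee$, to which Lemma~\ref{lem:local} and
Proposition~\ref{pp:irred} also apply. Hence $\A$ acts irreducibly. The GNS representation
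of $\om_\La$ is $\HH_{\La,\La}$ with $\Om=\rho_j^{1/2}$, and $\om_\La$ is pure.

\subsection{The transfer matrix}
Define $K_j$ by $q^{2K_j}\xi=\rho_j\xi\tilde\rho_j^{-1}$. It has pure point spectrum. Put
\[
T_j(\theta)=e^{\ii\theta K_{j-1}}e^{-\ii\theta K_j},\qquad T=T_1,
\]
so that
\begin{equation}\label{eq:boost}
e^{\ii\theta K_j}\,T_j(\theta')\,e^{-\ii\theta K_j}=T_j(\theta)^{-1}T_j(\theta+\theta').
\end{equation}
By Lemma~\ref{lem:local}, $\sigma_\theta=\Ad e^{\ii\theta K_1}$ and
$\alpha_\theta=\Ad T(\theta)$ are automorphisms of $\A$ that do not depend on the sector.
They have period $4\pi$ in $\theta$.

\begin{prop}\label{pp:T}\mbox{}
\begin{enumerate}
\item $T_j(\theta)$ extends to a weakly continuous family of contractions on
$0\le\operatorname{Im}\theta\le\eta$, holomorphic in the interior. The operator
$T_j(\ii\eta)$ is an isometry.
\item $T_j(\theta)$ is a scalar multiple of $T(\theta)$, and the $T(\theta)$ commute. The
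automorphisms $\alpha_\theta$ commute with translations.
\item After decreasing $\theta_0$, the functions $\alpha_\theta(a)$ and $T(\theta)\xi$
extend holomorphically to $|\theta|<\theta_0$, for all local $a$ and a dense set of $\xi$.
One has $\alpha_\theta(a)=a+\ii\theta\,\partial a+O(\theta^2)$.
\end{enumerate}
\end{prop}
\begin{proof}
For $\xi=x\tilde\rho_j^{1/2}$, Theorem~\ref{th:VO}(2) gives
\begin{equation}\label{eq:isom}
\|q^{K_j}\xi\|^2=\Tr(\rho_jxx^*)=\|q^{K_{j-1}}\xi\|^2 .
\end{equation}
Now (1) follows from the three lines theorem.

Up to a phase, $T_j$ replaces $x$ by $Y_{j-1}x\widetilde Y_{j-1}^*$. If $x$ maps
$\widetilde V_{j+1}$ to $V_{j+1}$, then it commutes with $\Rc_j$. So~\eqref{eq:exchange}
shows that $T_j(\theta)$ and $T_{j+1}(\theta)$ are proportional, and $\alpha_\theta$
commutes with translations. Comparing
$T_j(\theta+\theta')=e^{\ii\theta'K_{j-1}}T_j(\theta)e^{-\ii\theta'K_j}$ for $j=1,2$ gives,
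for fixed $\theta'$,
\[
T(\theta')T(\theta)T(\theta')^{-1}=\chi(\theta)T(\theta)
\]
with a scalar $\chi(\theta)$. By (1), each function
$\chi(\theta)^n\langle\xi,T(\theta)\xi\rangle$ with $n\in\Z$ extends holomorphically to the
strip, with bound $\|\xi\|^2$. So $\chi$ has a meromorphic extension of modulus one. Hence
$\chi=\chi(0)=1$.

For $a$ supported on the sites $>j$ one has $\alpha_\theta(a)=Y_{j-1}aY_{j-1}^*$, and
Lemma~\ref{lem:local} applies. The vector $\xi_0=|u_1\rangle\langle\tilde u_1|$ is an
eigenvector of $K_1$, and by Theorem~\ref{th:VO}(2) it is an analytic vector for $K_0$.
For the dense set take $\Al\xi_0$.
\end{proof}

\begin{lemma}\label{lem:diag}
Let $T(\theta)$, $-\theta_0<\theta<\theta_0$, be commuting unitaries on a separable Hilbert
space. Suppose that $T(\theta)\xi$ extends holomorphically to $|\theta|<\theta_0$ for a
dense set of $\xi$. Then the space can be identified with some $L^2(\mathcal{X})$ so that
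$T(\theta)$ is multiplication by $t(x,\theta)$, with $t(x,\cdot)$ holomorphic in the disc
and of modulus one on the real diameter.
\end{lemma}
\begin{proof}
Diagonalize the family and write $T(\theta)\xi=\sum_m\theta^m\xi_m$. The series
$\sum_m\|\xi_m\||\theta|^m$ converges in the disc, so $\sum_m\theta^m\xi_m(x)$ does for
almost all $x$. Divide by $\xi(x)$, and use countably many $\xi$ whose supports cover
$\mathcal{X}$.
\end{proof}

In this situation put $\kappa(x,\theta)=-\ii\,\frac{d}{d\theta}\log t(x,\theta)$, and write
$\kappa(\theta)$ for the multiplication operator. For small real $\theta$ define a
translation invariant derivation $\partial^\theta:\Al\to\A$ by
$\partial^\theta a=-\ii\,\alpha_\theta^{-1}\frac{d}{d\theta}\alpha_\theta(a)$. Thus
$\partial^0=\partial$.

\begin{prop}\label{pp:Harnack}
The state $\om=\om_\La$ is a ground state, and $\alpha_\theta$ commutes with $\tau_t$.
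There is a constant $C_0$ such that for $a\in\Al$ and real $|\theta|\le\theta_0/2$
\begin{equation}\label{eq:Harnack}
C_0^{-1}\om(a^*\partial a)\le\om(a^*\partial^\theta a)\le C_0\,\om(a^*\partial a).
\end{equation}
\end{prop}
\begin{proof}
In $\HH_{\La,\La}$ we have $T(\theta)\Om=\Om$, so
$(\partial^\theta a)\Om=\kappa(\theta)a\Om$. By reflection $t(x,\cdot)$ has no zero in the
disc. The harmonic function $-\log|t(x,\cdot)|$ vanishes on the diameter, and is
nonnegative above it by Proposition~\ref{pp:T}(1). Its normal derivative is
$\kappa(x,\theta)$. Poisson's formula for a half disc gives
$0\le C_0^{-1}\kappa(x,0)\le\kappa(x,\theta)\le C_0\kappa(x,0)$. Finally $H=\kappa(0)$
commutes with $T(\theta)$.
\end{proof}

\section{Inequalities for finite chains}\label{s:ineq}
A \textbf{channel} is a finite family $\mathbf{a}=(a_m)$ of local operators with
$\sum a_m^*a_m=1$. It sends a state $\phi$ to $\sum\phi(a_m^*\cdot a_m)$, and changes the
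energy by $\sum\phi(a_m^*\partial a_m)$. The state on an interval $J$ can be reset to any
state $\phi$ by a channel. Hence a ground state satisfies $\om(H_J)\le\phi(H_J)+C$.

In particular all $\om_\La$ have the same energy per site. We subtract it from $\hh$. Then
for all intervals $J$ and all ground states $\om$
\begin{equation}\label{eq:surface}
H_J\ge-C,\qquad\om(H_J)\le C .
\end{equation}
For a state $\phi$ on the sites $[1,n]$, let $\wt(\phi)$ be the expected total classical
weight, and put
\[
B_n(\phi)=\sum_{j=1}^{n-1}j\,\phi(\hh_j)=\sum_{j=1}^{n-1}\phi(H_{[j,n]}).
\]

\begin{prop}\label{pp:ineq}\mbox{}
\begin{enumerate}
\item Every state on $[1,n]$ satisfies $\frac{h^\vee}{2\ell}|\wt(\phi)|^2\le B_n(\phi)+Cn$.
\item For fixed $R$, the states with $\phi(H_{[1,n]})\le R$ have entropy $O(\sqrt n)$.
\item For fixed $R$, these states satisfy $|\wt(\phi)|=o(\sqrt n)$, uniformly in $\phi$.
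\end{enumerate}
\end{prop}
\begin{proof}
Apply~\eqref{eq:exchange} to $\Om$ and differentiate at $0$. With the new normalization of
$\hh$ this gives $\lambda_j\Rc_j=1+\ii\theta(\hh_j-\nu_j)+o(\theta)$, where
\[
\nu_j=\om_\La(\hh_j-D_{j-1}+2D_j-D_{j+1}).
\]
The sequence $\nu_j$ is periodic with mean zero.

In $e^{\ii\theta D_0}=Y_0\cdots Y_{n-1}e^{\ii\theta D_n}$, use~\eqref{eq:exchange} to write
each $Y_j$ as $Y_{n-1}$ times a product of factors $\lambda_m\Rc_m$. Differentiate at $0$
on $W^{\otimes n}\otimes u_n$, which lies in the domain of $D_{n-1}$ by
Theorem~\ref{th:VO}(2). In the state $\phi\otimes|u_n\rangle\langle u_n|$ on $V_0$ we
obtain
\[
\langle D_0\rangle=\sum_{j<n}j\,(\phi(\hh_j)-\nu_j)+n\langle D_{n-1}\rangle
=B_n(\phi)+O(n).
\]
Now (1) follows from~\eqref{eq:parabola}. If $\phi(H_{[1,n]})\le R$, then every subinterval
has energy at most $R+C$ by~\eqref{eq:surface}. So $\langle D_0\rangle=O(n)$. The entropy
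is at most $s\langle D_0\rangle+\log\Tr e^{-sD_0}$, and~\eqref{eq:trace} with $s=n^{-1/2}$
gives (2).

Suppose that (3) fails. By (1) there are states $\phi_m$ of energy at most $R$ on $n_m$
sites, with $n_{m+1}\ge4n_m$, and a vector $\mu\ne0$ such that
$|\wt(\phi_m)/\sqrt{n_m}-\mu|\le|\mu|/3$. Fix $K$ and let $N\to\infty$. Concatenate
$\lfloor N/\sqrt{n_m}\rfloor$ copies of $\phi_m$ for $m=1,\dots,K$, in this order.

The length is $O(N)$, and the weight has norm at least $KN|\mu|/2$. Each copy contributes
to $B_n$ at most $C$ times the position of its right end. For a copy of $\phi_m$ this
position is at most $2N\sqrt{n_m}$. Hence $B_n\le CKN^2$, with $C$ independent of $K$. For
large $K$ this contradicts (1).
\end{proof}

\section{The gap}\label{s:gap}
Let $\GG$ be the set of all translation invariant ground states.

\begin{theorem}\label{th:gap}
Almost every state in the central decomposition of any $\om\in\GG$ is gapped.
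\end{theorem}

The three subsections below give the proof.

\subsection{Conserved charges}
\begin{lemma}\label{lem:transfer}
Every $\om\in\GG$ satisfies~\eqref{eq:Harnack} and $\om\circ\alpha_\theta=\om$ for
$|\theta|\le\theta_0/2$.
\end{lemma}
\begin{proof}
Let $\partial'$ be $\partial^\theta-C_0^{-1}\partial$ or $C_0\partial-\partial^\theta$. Put
$\Gamma(\phi,\mathbf{a})=\sum_m\phi(a_m^*\partial'a_m)$. Let $\mathbf{b}$ reset the sites
$[-n,n]$ to $\om$, and let $\phi_n$ be the image of $\om_\La$ under $\mathbf{b}$.
By~\eqref{eq:surface} and Proposition~\ref{pp:Harnack},
$0\le\Gamma(\om_\La,\mathbf{b})\le C$. For any channel $\mathbf{a}$ the Leibniz rule gives
\[
\Gamma(\phi_n,\mathbf{a})+\Gamma(\om_\La,\mathbf{b})=\Gamma(\om_\La,\mathbf{ab})\ge0 .
\]
Letting $n\to\infty$ gives $\Gamma(\om,\mathbf{a})\ge-C$. Apply this to a product of $N$
translates of $\mathbf{a}$, and let their mutual distances tend to infinity. This gives
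$N\Gamma(\om,\mathbf{a})\ge-C$, so $\Gamma(\om,\mathbf{a})\ge0$.

We now expand to first order in $s$. The unitary channels $e^{\ii sa}$ with $a=a^*$ give
$\om\circ\partial'=0$. The channels $(\sqrt s\,a,\sqrt{1-sa^*a})$ then give
$\om(a^*\partial'a)\ge0$, which is~\eqref{eq:Harnack}. Finally $\om\circ\alpha_\theta$ also
lies in $\GG$, so
$\frac{d}{d\theta}\om(\alpha_\theta(a))=\ii\,(\om\circ\alpha_\theta)(\partial^\theta a)=0$.
\end{proof}

\subsection{The winding number}
\begin{prop}\label{pp:winding}
There is $\gamma>0$ such that, for every $\om\in\GG$, the GNS Hamiltonian has no spectrum
in $(0,\gamma)$.
\end{prop}
\begin{proof}
For small $\theta$ define $T(\theta)a\Om=\alpha_\theta(a)\Om$ in the GNS space of $\om$.
Lemma~\ref{lem:diag} applies, and $H=\kappa(0)$.

Let $G$ be $\kappa(\theta)-C_0^{-1}H$ or $C_0H-\kappa(\theta)$. On the core $\Al\Om$ of
$H$, the form of $G$ lies between $0$ and $C_0H$. It therefore extends continuously to a
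nonnegative form on the domain of $H$. If $\xi$ lies in the domains of both $G$ and $H$,
then pairing $\xi$ with approximants from the core shows that the extension takes the value
$\langle G\xi,\xi\rangle$. Hence $G\ge0$, that is,
\begin{equation}\label{eq:pointwise}
C_0^{-1}\kappa(x,0)\le\kappa(x,\theta)\le C_0\,\kappa(x,0)
\end{equation}
for small $\theta$ and almost all $x$.

The state $\om\circ\sigma_\theta$ is translation invariant, because the translate
$\Ad e^{\ii\theta K_0}$ of $\sigma_\theta$ equals $\alpha_\theta\sigma_\theta$.
By~\eqref{eq:boost},
\[
\sigma_\theta\alpha_{\theta'}=\alpha_\theta^{-1}\alpha_{\theta+\theta'}\sigma_\theta .
\]
Differentiating at $\theta'=0$ gives
$\sigma_\theta(\partial a)\Om=\kappa(\theta)\sigma_\theta(a)\Om$. Since
$\kappa(\theta)\ge0$, we get $\om\circ\sigma_\theta\in\GG$ for small $\theta$. By
iteration this holds for all $\theta$, and $\om$ is invariant under all $\alpha_\theta$.

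So $T(\theta)$ is defined for all real $\theta$ and has period $4\pi$. The corresponding
family for $\om\circ\sigma_\theta$ is $T(\theta)^{-1}T(\theta+\theta')$. Apply the first
part of the proof to finitely many of these states. It follows that $t(x,\cdot)$ is a real
analytic loop in the unit circle, and that~\eqref{eq:pointwise} holds for all $\theta$ with
a larger constant independent of $\om$. Since
$\int_0^{4\pi}\kappa(x,\theta)\,d\theta\in2\pi\Z$, the number $\kappa(x,0)$ is either zero
or bounded away from zero.
\end{proof}

\subsection{Absence of zero modes}
\begin{proof}[Proof of Theorem~\ref{th:gap}]
Let $P$ project onto $\ker H$. Choose an even real Schwartz function $f$ of integral $1$
whose Fourier transform is supported in $(-\gamma,\gamma)$. For local $a$ put
$x=\int f(t)\tau_t(a)\,dt$. Then $xP=Px=PaP$. For small $s>0$ put $x_1=\sqrt s\,x$ and
$x_0=\sqrt{1-sx^*x}$. We claim that
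\begin{equation}\label{eq:rigid}
\om(x_0^*bx_0+x_1^*bx_1)=\om(b)\qquad(b\in\A).
\end{equation}

Suppose that this fails for a local self-adjoint $b$. By (G2), truncating $x$ gives a
channel $(x_{0,L},x_{1,L})$ on $[-L,L]$ with $\|x_{m,L}-x_m\|=O(L^{-\infty})$. On operators
supported in $[-L,L]$ the derivation $\partial$ has norm $O(L)$, and $Hx_m\Om=0$. By
telescoping, the channel changes the energy of $\om$ by $O(L^{-\infty})$.

Take $L^2$ translates of this channel at spacing $3L$, and apply each independently with
probability $\frac12$. The resulting state on $3L^3$ sites has bounded energy. By
Proposition~\ref{pp:ineq}(2) its entropy is $O(L^{3/2})$. On the other hand, measuring the
translate of $b$ in each block gives a fixed positive amount of information about the
choice made in that block. The choices are independent, so Holevo's bound shows that the
entropy is at least $\epsilon L^2$. This contradiction proves~\eqref{eq:rigid}.

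To first order in $s$ we get $2\om(x^*bx)=\om(x^*xb+bx^*x)$. Adding scalars to $a$ gives
$\om(xb)=\om(bx)$, and then $(xx^*-x^*x)\Om=0$. By polarization and continuity,
$yz\Om=zy\Om$ for all $y,z\in P\A''P$. The vector $\Om$ is cyclic for this algebra in
$P\HH$, so the algebra is abelian. It therefore equals $\mathcal{Z}P$, where $\mathcal{Z}$
is the center of $\A''$. Thus $P\HH$ is the closure of $\mathcal{Z}\Om$.

Apply $H\ge\gamma(1-P)$ to the vectors $za\Om$, with $z$ a central projection and $a$ in a
countable dense set of local operators. This gives~\eqref{eq:gapped} for almost every
component.
\end{proof}

\section{Quantum affine symmetry of a gapped state}\label{s:sym}
Write $x^{(j)}$ for $x\in U$ acting at the site $j$. Call a state $\om$ \textbf{recurrent}
if, for each $i\in I$, neither $|\sum_{0<j\le n}\om(h_i^{(j)})|$ nor
$|\sum_{-n<j\le0}\om(h_i^{(j)})|$ tends to infinity.

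\begin{theorem}\label{th:sym}
A gapped recurrent state is one of the $\om_\La$.
\end{theorem}

Throughout this section $\om$ is such a state. We use the factorization (G3), with
$\RR_{j-1}=W\otimes\RR_j$. Now $\rho_j$ denotes the density matrix of $\om$ on $\RR_j$. Let
$\Su_j$ be its support, and let $\Su_j^0$ be the span of its eigenvectors in $\Su_j$. Let
$H^{-1}$ be the inverse of $H$ on $\Om^\perp$, extended by zero.

\subsection{The Cartan generators}
\begin{lemma}\label{lem:Cartan}
For $i\in I$ and $j\in\Z$ there are self-adjoint operators $Q^+_{i,j}$ on $\RR_j$ and
$Q^-_{i,j}$ on $\LL_j$ that generate the rotations of the two half chains by $h_i$. They
satisfy
\[
Q^+_{i,j-1}-Q^+_{i,j}=h_i^{(j)}=Q^-_{i,j}-Q^-_{i,j-1},\qquad(Q^+_{i,j}+Q^-_{i,j})\Om=0 .
\]
For fixed $j$ the $Q^+_{i,j}$ commute with each other and with $\rho_j$. For each real
$\lambda$, the expectation of $\exp\lambda(Q^\pm_{i,j}-\om(Q^\pm_{i,j}))$ is bounded
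uniformly in $j$.
\end{lemma}
\begin{proof}
For an interval $J$ let $Q_J=\sum_{j\in J}(h_i^{(j)}-\om(h_i^{(j)}))$. Then $\partial Q_J$
is bounded and supported at the two ends of $J$. So $Q_J\Om=H^{-1}(\partial Q_J)\Om$ tends
weakly to $0$ as $J$ exhausts $\Z$. Hence $\om([Q_J,a])\to0$, and $\om$ is invariant under
the rotations.

The implementing one-parameter groups normalize both half chains, so they factor. This
defines $Q^\pm_{i,j}$, up to one additive constant for each $i$. The groups on $\RR_j$
commute with $\rho_j$, and commute with each other up to phases. The phases are trivial,
because $\rho_j$ has a finite-dimensional eigenspace.

For the moments let $F=\sum_j\chi_j(h_i^{(j)}-\om(h_i^{(j)}))$, where $\chi=1$ on $J$ and
decreases linearly to $0$ over $L$ sites on each side. Put $a=e^{\lambda F/2}$ and
$Z(\lambda)=\om(e^{\lambda F})$. For $|\lambda|\le L$,
\[
\om(a\,\partial a)=\frac12\sum_j\om\bigl(a\,(2\hh_j-a\hh_ja^{-1}-a^{-1}\hh_ja)\,a\bigr)
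\le\frac{C\lambda^2}{L}Z(\lambda).
\]
So~\eqref{eq:gapped} gives $(1-C\lambda^2/L)Z(\lambda)\le Z(\lambda/2)^2$. Choose
$L\ge2C\lambda^2$ and iterate. Since $Z(\lambda/2^m)^{2^m}\to1$, the number $Z(\lambda)$ is
bounded by an absolute constant. As $\|F-Q_J\|\le CL$, we conclude that
$\om(e^{\lambda Q_J})$ is bounded uniformly in $J$.

Up to a constant, $Q_{(j,n]}=Q^+_{i,j}-Q^+_{i,n}$. As $n\to\infty$ the two terms become
independent, since $\om$ is pure. So a limit law of $Q_{(j,n]}$ is the law of $Q^+_{i,j}$
plus an independent variable. This limit has mean zero and obeys the same moment bounds.
Jensen's inequality now gives the assertion.
\end{proof}

\subsection{The Chevalley generators}
Put $t_i=q_i^{Q^+_{i,j}}$ on $\Su_j^0$.

\begin{prop}\label{pp:e}
On each $\Su_j^0$ there are operators $e_i$ of weight $\alpha_i$, with adjoints $e_i^*$ on
$\Su_j^0$, such that $\rho_je_i=q_i^{-2}e_i\rho_j$. For $\xi\in\Su_{j-1}^0$ and
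$\xi'\in W\otimes\Su_j^0$ one has
\begin{equation}\label{eq:coproduct}
\langle\xi',x\xi\rangle=\langle\Delta(x^*)\xi',\xi\rangle\qquad(x=e_i,\ e_i^*,\ t_i).
\end{equation}
\end{prop}
\begin{proof}
Fix $i$ and omit it from $Q^\pm_{i,j}$. Put
\[
E_j=q_i^{-Q^-_{j-1}}e_i^{(j)},\qquad J_j=[\hh_j,E_j]+d_iE_j .
\]
The operator $E_j$ commutes with $\hh_m$ unless $m=j-1$ or $m=j$. By~\eqref{eq:h},
$[\hh_{j-1}+\hh_j,E_j]=J_j-J_{j-1}$. We claim that
\begin{equation}\label{eq:current}
HE_j\Om=(J_j-J_{j-1})\Om,\qquad HE_j^*\Om=(J_{j-1}^*-J_j^*)\Om .
\end{equation}
Indeed, let $g_s=e^{\ii sQ_j^-}$. The operators $g_sHg_s^{-1}$ and
$H+g_s\hh_jg_s^{-1}-\hh_j$ generate the same automorphisms, so they differ by a scalar.
This scalar is additive and bounded in $s$, hence zero. Thus $Hg_s\Om=[\hh_j,g_s]\Om$. This
extends to complex $s$, by Lemma~\ref{lem:Cartan} and because $H$ is closed. The Leibniz
rule now gives~\eqref{eq:current}.

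By recurrence there are sequences $n\to+\infty$ and $n'\to-\infty$ along which
$\om(Q^-_j)$ is bounded. Along them $J_j\Om$ and $J_j^*\Om$ tend weakly to $0$. To see
this, write $J_j\Om=x_jq_i^{-Q^-_{j-1}}\Om=x_jq_i^{Q^+_{j-1}}\Om$, where $x_j$ is a
translate of a fixed local operator of weight $\alpha_i$. By Lemma~\ref{lem:Cartan} the
exponential may be truncated with a uniformly small error. What remains is a bounded
sequence of operators of expectation zero whose supports move to infinity.

Summing~\eqref{eq:current}, we find that $\sum_{0<j\le n}E_j\Om$ and
$-\sum_{n'<j\le0}E_j\Om$ have the same weak limit $-H^{-1}J_0\Om$. The corresponding sums
of the $E_j^*\Om$ also have a common weak limit. Now
$\sum_{0<j\le n}E_j=q_i^{-Q_0^-}\otimes X_n$, where $X_n$ is the action of $e_i$ on the
sites $(0,n]$. The operator $Z_{n'}=\sum_{n'<j\le0}E_j$ acts on $\LL_0$.

Take a Schmidt decomposition $\Om=\sum_ap_a^{1/2}l_a\otimes r_a$ into weight vectors, with
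$t_ir_a=\tau_ar_a$. It follows that $X_nr_a$ and $X_n^*r_a$ have weak limits $e_ir_a$ and
$e_i^*r_a$, and that these lie in $\Su_0$. Put $y=\langle r_b,e_ir_a\rangle$ and
$z=\lim\langle l_a,Z_{n'}l_b\rangle$. Pairing the two limit identities with
$l_a\otimes r_b$ and $l_b\otimes r_a$ respectively gives
\[
p_a^{1/2}\tau_a\,y=-p_b^{1/2}z,\qquad p_b^{1/2}\tau_b\,y=-p_a^{1/2}z .
\]
If $y\ne0$, then $\tau_b=q_i^2\tau_a$, and so $p_b=q_i^{-2}p_a$. The eigenspaces of
$\rho_0$ in $\Su_0$ are finite-dimensional, so $e_i$ and $e_i^*$ preserve $\Su_0^0$.

The same construction applies at every $j$, with the same sequences.
Equation~\eqref{eq:coproduct} is the limit of the coproduct formula for finite chains.
\end{proof}

\begin{prop}\label{pp:relations}
For a suitable choice of the constants in Lemma~\ref{lem:Cartan}, each $\Su_j$ is a Hilbert
sum of modules $\Vb(\La)$, all of one level $k$ that does not depend on $j$. On each
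summand $\rho_j$ is a multiple of $q^{2D}$. The inclusion
$\Su_{j-1}\subset W\otimes\Su_j$ is an intertwiner.
\end{prop}
\begin{proof}
Put $f_i=q_it_ie_i^*$. For $i,m\in I$ define on $\Su_j^0$
\[
A_j=t_i\Bigl([e_i,f_m]-\delta_{im}\frac{t_i}{q_i-q_i^{-1}}\Bigr).
\]
One has $[\Delta e_i,\Delta f_m]=[e_i,f_m]\otimes t_m+t_i^{-1}\otimes[e_i,f_m]$. So
by~\eqref{eq:coproduct} the inclusion carries $A_{j-1}$ to $1\otimes A_j$, and likewise for
the adjoints.

The operator $A_j$ is a direct sum of maps between finite-dimensional eigenspaces of
$\rho_j$, so its closure is its maximal extension. Hence the inclusion also intertwines the
contractions $A_j(1+A_j^*A_j)^{-1/2}$. Thus the contraction with index $j$ agrees on
$\Su_j$ with a contraction acting on $\RR_n$, for every $n>j$. It is therefore a scalar,
independent of $j$.

For $i\ne m$ the scalar is zero, because $A_j$ has nonzero weight. For $i=m$ we obtain
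\[
[e_i,f_i]=\frac{t_i-\gamma_it_i^{-1}}{q_i-q_i^{-1}}
\]
with a constant $\gamma_i$. A weight vector $u$ with the largest eigenvalue of $\rho_j$ is
killed by $e_i$, and $\|f_iu\|^2\ge0$ forces $\gamma_i>0$. Adding a constant to
$Q_{i,j}^+$ makes $\gamma_i=1$.

Each $e_i$ raises the eigenvalue of $\rho_j$. So $\Su_j^0$ is an orthogonal sum of
subspaces, each generated by a singular weight vector that is an eigenvector of $\rho_j$.
Positivity of the norms $\|f_i^nu\|$ makes the weight $\La$ of such a vector dominant and
integral. The relations just proved determine all inner products, so the subspace is
$V(\La)$. The operator $\sum_ia_i^\vee Q^+_{i,j}$ commutes with $\A$ and does not depend on
$j$, so it is a scalar $k$. The last assertion is~\eqref{eq:coproduct}.
\end{proof}

\subsection{The level}
\begin{prop}\label{pp:level}
One has $k=\ell$.
\end{prop}
\begin{proof}
The inclusion $\Su_0\subset W\otimes\Su_1$ yields a nonzero vertex operator of level $k$.
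So $k\ge\ell$ by Theorem~\ref{th:VO}(3).

Let $D_j$ act as $D$ on each summand of $\Su_j$. By Proposition~\ref{pp:relations} the
numbers $\om(D_j)$ are bounded, and the weight on $\Su_j$ has exponential moments bounded
uniformly in $j$. Fix a summand of $\Su_0$ with highest weight vector $u$ and
$\rho_0u=pu$. Let $\xi$ be an extremal unit vector in it, of classical weight $\mu$ and
with $D_0\xi=N\xi$. We let $|\mu|\to\infty$, so that
\begin{equation}\label{eq:N}
N=\frac{h^\vee}{2k}|\mu|^2+O(|\mu|).
\end{equation}
Write $\langle\,\cdot\,\rangle_\xi$ for the state of $\xi$. The constants below do not
depend on $\xi$. For $y\ge0$ on $\RR_0$ we have
\begin{equation}\label{eq:dom}
\langle y\rangle_\xi\le Cq^{-2N}\om(y),\qquad\langle y\rangle_u\le C\om(y).
\end{equation}

\emph{The weight of $\xi$ lies within distance $O(N)$.} Apply (G4) with $x$ the projection
onto the Schmidt partner of $\xi$. For $y$ on $\RR_n$ it gives
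$|\langle y\rangle_\xi-\om(y)|\le Cq^{-2N}e^{-\epsilon n}\|y\|$. Take $n=\lceil AN\rceil$
with $A$ a large constant. Let $y$ be the weight on $\RR_n$ truncated at $n$, and estimate
the remainder by~\eqref{eq:dom}. It follows that the expected weight on $\RR_n$ is bounded.
So the sites $[1,n]$ carry the expected weight $\mu+O(1)$.

\emph{The energy of $\xi$.} By~\eqref{eq:h} the operator
$\hh_j+\frac{d_i}2(h_i^{(j)}-h_i^{(j+1)})$ commutes with $U_i$. So does
$D_j+\frac{d_i}{2}Q^+_{i,j}$. Hence $\hh_j-D_{j-1}+2D_j-D_{j+1}$ has the same expectation
at the two ends of any $U_i$-string, and therefore in $\xi$ and in $u$. The quantities
$\langle H_J\rangle_u$ and $\langle D_j\rangle_u$ are bounded, by~\eqref{eq:surface}
and~\eqref{eq:dom}. With $s_j=\langle D_j-D_{j+1}\rangle_\xi$ we get
\[
\langle H_{[a,b]}\rangle_\xi=s_{a-1}-s_{b-1}+O(1).
\]
By~\eqref{eq:surface}, $s_a\ge s_b-C$ for $a<b$. For fixed $\xi$ the sequence
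$\langle D_j\rangle_\xi$ is bounded, so $\limsup s_b\ge0$ and $s_a\ge-C$. Moreover
$\sum_{j<L}s_j\le N$ for every $L$, so $s_L\le N/L+C$. Consequently
\begin{equation}\label{eq:profile}
\langle H_{(L,n]}\rangle_\xi\le N/L+C,\qquad B_L(\langle\,\cdot\,\rangle_\xi)\le N+CL .
\end{equation}

\emph{Comparison.} Fix a small $\vartheta>0$ and take $L=\lceil\vartheta N\rceil$.
By~\eqref{eq:profile} and Proposition~\ref{pp:ineq}(3), the sites $(L,n]$ carry the weight
$o(\sqrt N)$. So the sites $[1,L]$ carry the weight $\mu+o(|\mu|)$.
Proposition~\ref{pp:ineq}(1) and~\eqref{eq:profile} give
\[
\frac{h^\vee}{2\ell}|\mu|^2\le(1+C\vartheta+o(1))N .
\]
Since $\vartheta$ is arbitrary, \eqref{eq:N} implies $k\le\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sym}]
Since $k=\ell$, Theorem~\ref{th:VO} shows that each irreducible submodule of $\Su_{j-1}$
equals $W\otimes V'$ for an irreducible submodule $V'$ of $\Su_j$. The identification is
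the vertex operator. Iterating, we see that such a submodule is invariant under
$\A_{>j-1}$, so it is all of $\RR_{j-1}$. Thus the spaces $\RR_j$ and the matrices $\rho_j$
are those that define some $\om_\La$.
\end{proof}

\section{The classification}\label{s:class}

\subsection{Periodic ground states}
\begin{prop}\label{pp:periodic}
Each $\om_\La$ is gapped, and every periodic ground state is a convex combination of the
$\om_\La$.
\end{prop}
\begin{proof}
The average of the translates of $\om_\La$ lies in $\GG$, and these translates form its
central decomposition. So $\om_\La$ is gapped by Theorem~\ref{th:gap}.

Let $\om\in\GG$. Its central measure is translation invariant, so the numbers
$\om'(h_i^{(j)})$ form a bounded stationary sequence as $\om'$ runs over the components. By
Proposition~\ref{pp:ineq}(3) the partial sums are $o(n)$. Kesten's theorem~\cite{Ke} says
that, almost surely, stationary sums that tend to $+\infty$ or $-\infty$ do so at least
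linearly. Since the steps are bounded, almost every component is recurrent. By
Theorems~\ref{th:gap} and~\ref{th:sym} almost every component is one of the $\om_\La$.

A periodic ground state is dominated by a multiple of its average over translations. So it
too is a combination of the inequivalent pure states $\om_\La$.
\end{proof}

\subsection{Arbitrary ground states}
\begin{prop}\label{pp:sector}
The GNS representation of a pure ground state $\om$ is one of the sectors $\HH_{\La,\Lt}$.
\end{prop}
\begin{proof}
Let $m$ be a common period of the $\om_\La$. Let $\bar\om$ be a limit of Ces\`aro averages
of $\om$ as seen from the sites $m,2m,3m,\dots$. It is a periodic ground state, so some
$\om_\La$ occurs in it with positive coefficient.

Consider two uncoupled copies of the chain. Let $F$ exchange the two copies on an interval
$(j,n]$. Then $F^*\partial F=X_j+X_n$, where $X_j$ is the translate to the bond $(j,j+1)$ of
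a fixed self-adjoint operator $X=X_0$.

In $\HH_{\La,\La}\otimes\HH_{\La,\La}$ the exchange of the two right half chains is a
unitary involution $F_+$, and $F_+HF_+-H-X$ is a scalar. The scalar is zero, because
$F_+XF_+=-X$. Thus $H+X$ has a zero eigenvalue. This representation is a summand of the GNS
representation of $\bar\om\otimes\om_\La$, in which local vectors form a core. So for any
$\vartheta>0$ there is a local operator $b$ such that
\[
(\bar\om\otimes\om_\La)(\vartheta g-f)>0,\qquad g=b^*b,\quad f=b^*(\partial b+Xb).
\]

Put $\om^{(2)}=\om\otimes\om_\La$, and denote translates by subscripts. For infinitely many
positive multiples $j$ of $m$, the number $\om^{(2)}(\vartheta g_j-f_j)$ exceeds a fixed
positive constant. By the Schwarz inequality $\om^{(2)}(g_j)$ is then bounded away from
zero. Fix one such $j$, let $n\to\infty$ through the others, and put $a=Fb_jb_n$. Then
\[
a^*a=g_jg_n,\qquad a^*\partial a=f_jg_n+g_jf_n .
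\]
Since $\om^{(2)}$ is pure, these expectations factor asymptotically. So for large $n$ the
normalized vector $a\Om$ has total energy at most $3\vartheta$.

Both Hamiltonians are nonnegative, and $\om_\La$ is gapped. If $\vartheta$ is small, the
second copy is therefore within $\frac12$ of $\om_\La$ in norm. For $0\le y\le1$ supported
between the supports of $b_j$ and $b_n$, we obtain
\[
\om_\La(y)-\frac12\le\frac{\om^{(2)}(a^*(1\otimes y)a)}{\om^{(2)}(a^*a)}
=\frac{\om^{(2)}(g_jg_n(y\otimes1))}{\om^{(2)}(g_jg_n)}\le C\om(y),
\]
with $C$ independent of $n$. Hence $\om$ and $\om_\La$ are not disjoint on a right half
chain. Both restrictions are factor states, so they are quasi-equivalent. Thus $\A_{>0}$
acts on the GNS space of $\om$ as a multiple of $\Vb(\La)$. The same argument on the left
gives $\Lt$.
\end{proof}

\subsection{Domain walls}
\begin{prop}\label{pp:wall}
If $\HH_{\La,\Lt}$ is the GNS representation of a ground state, then $\La=\Lt$.
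\end{prop}
\begin{proof}
We return to the notation of section~\ref{s:states}, and let $H$ be the Hamiltonian of the
ground state. Since $\alpha_\theta$ commutes with $\tau_t$, the operator
$T(\theta)HT(\theta)^{-1}-H$ is a scalar. It is zero because $H$ is bounded below. So there
is a nonzero $\xi\in\ker H$ for which $T(\theta)\xi$ is analytic.

Differentiating $T(\theta)a\xi=\alpha_\theta(a)T(\theta)\xi$ and pairing with $\xi$ gives
$\langle\kappa(0)\xi,a\xi\rangle=\langle\xi,a\kappa(0)\xi\rangle$ for all local $a$. By
irreducibility $\kappa(0)\xi=\kappa_0\xi$ for a real number $\kappa_0$.

Let $\mathcal{X}_\theta=\{x\mid\kappa(x,\theta)=\kappa_0\}$. By~\eqref{eq:boost} the
projection onto $L^2(\mathcal{X}_\theta)$ is the conjugate by $e^{\ii\theta K_1}$ of the
projection onto $L^2(\mathcal{X}_0)$. So it is strongly continuous in $\theta$. By the
Borel--Cantelli lemma there is a sequence of nonzero $\theta_n\to0$ such that almost every
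$x\in\mathcal{X}_0$ lies in $\mathcal{X}_{\theta_n}$ for all large $n$. By analyticity
$\kappa(x,\cdot)$ is constant for these $x$. Hence $T(\theta)=e^{\ii\kappa_0\theta}$ on
$\mathcal{K}=L^2(\mathcal{X}_0)$. This holds for small $\theta$, and then for all $\theta$
by Proposition~\ref{pp:T}(1).

The space $\mathcal{K}$ is invariant under $e^{\ii\theta K_1}$ and all $T_j(\theta)$, hence
under all $e^{\ii\theta K_j}$. By Proposition~\ref{pp:T}(2) and~\eqref{eq:boost}, each $T_j$
acts on it by a character of $\mathbb{R}$. The character is trivial, because $T_j(\ii\eta)$
is an isometry. So all $K_j$ agree on $\mathcal{K}$ and have a common eigenvector
$\zeta\ne0$.

Let $a$ be supported in $(0,j]$. Choose operators $x_n:\widetilde V_j\to V_j$ of finite rank
such that $x_n\tilde\rho_j^{1/2}\to\zeta$ in the graph norm of $q^{K_j}$. Regard them as
operators $\widetilde V_0\to V_0$. By~\eqref{eq:isom}, $x_n\tilde\rho_0^{1/2}\to\zeta$ and
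$\rho_0^{1/2}x_n\to q^{K_0}\zeta$. Since $x_n$ commutes with $a$,
\[
\rho_0^{1/2}\,a\,\zeta=(q^{K_0}\zeta)\,a\,\tilde\rho_0^{1/2}.
\]
This holds for all $a\in\A_{>0}$. If $\La\ne\Lt$, then by Proposition~\ref{pp:irred} we can
let $a$ tend weakly to $1$ on $V_0$ and to $0$ on $\widetilde V_0$. This gives $\zeta=0$, a
contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Part (3) and the inequivalence are given by Lemma~\ref{lem:local} and
Proposition~\ref{pp:irred}. Part (2) follows from the construction and
Proposition~\ref{pp:periodic}. By Propositions~\ref{pp:sector} and~\ref{pp:wall}, a pure
ground state is a vector state of some $\HH_{\La,\La}$. Its Hamiltonian is then that of
$\om_\La$, whose kernel is $\C\Om$. So the state is $\om_\La$. Part (1) now follows from
(G1) and the Krein--Milman theorem. \qed

\subsection{Consequences}
\begin{corollary}\label{cor:limit}
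Every limit point of ground states of finite chains, with periodic or arbitrary boundary
terms, is a convex combination of the $\om_\La$. For the vector representation of
$A_n^{(1)}$, translation invariant ground states of periodic chains converge to
$\frac1{n+1}\sum_i\om_{\La_i}$.
\end{corollary}
\begin{proof}
Such limit points are ground states. In the second case translation permutes the
$\om_{\La_i}$ cyclically.
\end{proof}

Let $X_{B^{\otimes L},\lambda}(t)$ be the one-dimensional sum graded by coenergy, as
in~\cite{SS}, and let $c_L$ be the coenergy of the ground state path for $\ell\La_0$. As
$L\to\infty$ through multiples of the period, $t^{c_L}X_{B^{\otimes L},\lambda}(t^{-1})$
tends to the branching function $b_\lambda(t)$, which counts by degree the classical
components of highest weight $\lambda$ in $V(\ell\La_0)$~\cite{KMN1,HKOTT}. By~\cite{OSS}
one may replace $X$ by $M$. Theorem~\ref{th:main}(3) gives the following.

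\begin{corollary}\label{cor:X}
In the ground state $\om_{\ell\La_0}$, the probability that the half chain has classical
highest weight $\lambda$ is
\[
\frac{\dim_q(\lambda)\,b_\lambda(q^{2h^\vee})}{\sum_\mu\dim_q(\mu)\,b_\mu(q^{2h^\vee})},
\]
where $\dim_q$ denotes the quantum dimension.
\end{corollary}

\begin{example}
For every $\Delta>1$ the XXZ chain of Example~\ref{ex:XXZ} has exactly the two pure ground
states $\om_{\La_0}$ and $\om_{\La_1}$, and both are gapped. The weight of one site is the
difference of the weights of two half chains. The level one characters then give Baxter's
staggered magnetization
\[
|\om_{\La_i}(\sigma^z_j)|
=\frac{\sum_{n\in\Z}(1-4n)\,q^{4n^2-2n}}{\sum_{n\in\Z}q^{4n^2-2n}}
=\prod_{n\ge1}\Bigl(\frac{1-q^{2n}}{1+q^{2n}}\Bigr)^2 .
\]
\end{example}

\begin{thebibliography}{99}

\bibitem{AS} S. Aida and D. Stroock, \textit{Moment estimates derived from Poincar\'e and
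logarithmic Sobolev inequalities}, Math. Res. Lett. \textbf{1} (1994).

\bibitem{ADW} M. Aizenman, H. Duminil-Copin and S. Warzel, \textit{Dimerization and N\'eel
order in different quantum spin chains through a shared loop representation}, Ann. Henri
Poincar\'e \textbf{21} (2020).

\bibitem{AK} T. Akasaka and M. Kashiwara, \textit{Finite-dimensional representations of
quantum affine algebras}, Publ. RIMS \textbf{33} (1997).

\bibitem{Bax} R. J. Baxter, \textit{Exactly solved models in statistical mechanics},
Academic Press, 1982.

\bibitem{BF} D. Bernard and G. Felder, \textit{Quantum group symmetries in two-dimensional
lattice quantum field theory}, Nuclear Phys. B \textbf{365} (1991).

\bibitem{Bo} H.-J. Borchers, \textit{The CPT-theorem in two-dimensional theories of local
observables}, Comm. Math. Phys. \textbf{143} (1992).

\bibitem{BR} O. Bratteli and D. W. Robinson, \textit{Operator algebras and quantum
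statistical mechanics 2}, 2nd ed., Springer, 1997.

\bibitem{DJO} E. Date, M. Jimbo and M. Okado, \textit{Crystal base and $q$-vertex
operators}, Comm. Math. Phys. \textbf{155} (1993).

\bibitem{DFJMN} B. Davies, O. Foda, M. Jimbo, T. Miwa and A. Nakayashiki,
\textit{Diagonalization of the XXZ Hamiltonian by vertex operators}, Comm. Math. Phys.
\textbf{151} (1993).

\bibitem{Et} P. Etingof, \textit{On spectral theory of quantum vertex operators}, preprint,
1994.

\bibitem{FOS} G. Fourier, M. Okado and A. Schilling, \textit{Perfectness of
Kirillov--Reshetikhin crystals for nonexceptional types}, Contemp. Math. \textbf{506}
(2010).

\bibitem{FR} I. Frenkel and N. Reshetikhin, \textit{Quantum affine algebras and holonomic
difference equations}, Comm. Math. Phys. \textbf{146} (1992).

\bibitem{HK} M. Hastings and T. Koma, \textit{Spectral gap and exponential decay of
correlations}, Comm. Math. Phys. \textbf{265} (2006).

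\bibitem{HKOTT} G. Hatayama, A. Kuniba, M. Okado, T. Takagi and Z. Tsuboi, \textit{Paths,
crystals and fermionic formulae}, in: MathPhys Odyssey 2001, Birkh\"auser, 2002.

\bibitem{Her} D. Hernandez, \textit{The Kirillov--Reshetikhin conjecture and solutions of
$T$-systems}, J. Reine Angew. Math. \textbf{596} (2006); \textit{Kirillov--Reshetikhin
conjecture: the general case}, Int. Math. Res. Not. (2010).

\bibitem{IIJMNT} M. Idzumi, K. Iohara, M. Jimbo, T. Miwa, T. Nakashima and T. Tokihiro,
\textit{Quantum affine symmetry in vertex models}, Internat. J. Modern Phys. A \textbf{8}
(1993).

\bibitem{JM} M. Jimbo and T. Miwa, \textit{Algebraic analysis of solvable lattice models},
CBMS \textbf{85}, Amer. Math. Soc., 1995.

\bibitem{Kac} V. Kac, \textit{Infinite dimensional Lie algebras}, 3rd ed., Cambridge Univ.
Press, 1990.

\bibitem{KMN1} S.-J. Kang, M. Kashiwara, K. Misra, T. Miwa, T. Nakashima and A. Nakayashiki,
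\textit{Affine crystals and vertex models}, Internat. J. Modern Phys. A \textbf{7}, Suppl.
1A (1992).

\bibitem{KMN2} \bysame, \textit{Perfect crystals of quantum affine Lie algebras}, Duke Math.
J. \textbf{68} (1992).

\bibitem{Ka} M. Kashiwara, \textit{On level-zero representations of quantized affine
algebras}, Duke Math. J. \textbf{112} (2002).

\bibitem{KKOP1} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \textit{Monoidal
categorification and quantum affine algebras}, Compos. Math. \textbf{156} (2020).

\bibitem{KKOP2} \bysame, \textit{Simply laced root systems arising from quantum affine
algebras}, Compos. Math. \textbf{158} (2022).

\bibitem{Ke} H. Kesten, \textit{Sums of stationary sequences cannot grow slower than
linearly}, Proc. Amer. Math. Soc. \textbf{49} (1975).

\bibitem{KN} T. Koma and B. Nachtergaele, \textit{The complete set of ground states of the
ferromagnetic XXZ chains}, Adv. Theor. Math. Phys. \textbf{2} (1998).

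\bibitem{Lu} G. Lusztig, \textit{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem{Ma1} T. Matsui, \textit{On the absence of non-periodic ground states for the
antiferromagnetic XXZ model}, Comm. Math. Phys. \textbf{253} (2005).

\bibitem{Ma2} \bysame, \textit{Boundedness of entanglement entropy and split property of
quantum spin chains}, Rev. Math. Phys. \textbf{25} (2013).

\bibitem{NS} B. Nachtergaele and R. Sims, \textit{Locality estimates for quantum spin
systems}, in: New trends in mathematical physics, Springer, 2009.

\bibitem{OS} M. Okado and A. Schilling, \textit{Existence of Kirillov--Reshetikhin crystals
for nonexceptional types}, Represent. Theory \textbf{12} (2008); with erratum,
arXiv:0706.2224.

\bibitem{OSS} M. Okado, A. Schilling and T. Scrimshaw, \textit{Rigged configuration
bijection and proof of the $X=M$ conjecture for all nonexceptional affine types}, J. Algebra
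\textbf{516} (2018).

\bibitem{Ry} K. Ryan, \textit{The spin-$1/2$ Heisenberg XXZ chain and the Lorentz mirror
model with loop weight $2$}, arXiv:2608.21306.

\bibitem{SS} A. Schilling and M. Shimozono, \textit{$X=M$ for symmetric powers}, J. Algebra
\textbf{295} (2006).

\bibitem{Ta} T. Tanisaki, \textit{Characters of integrable highest weight modules over a
quantum group}, arXiv:1506.00826.

\bibitem{Th} H. B. Thacker, \textit{Corner transfer matrices and Lorentz invariance on a
lattice}, Physica D \textbf{18} (1986).

\bibitem{6V} \textit{Baxter's formulas for planar critical FK-percolation with $q>4$ and the
isotropic antiferroelectric 6-vertex model}, arXiv:2612.13690.

\end{thebibliography}

\end{document}
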